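\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\usepackage[margin=1.3in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{theoremintro}{Theorem}
\newtheorem*{problem}{Problem}
\theoremstyle{definition}
\newtheorem{defin}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\LL}{\mathbb L}
\renewcommand{\P}{\mathbb P}
\newcommand{\Gm}{\mathbb G_{\mathrm m}}
\newcommand{\OO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cU}{\mathcal U}
\newcommand{\CH}{\mathrm{CH}}
\newcommand{\SB}{\mathrm{SB}}
\newcommand{\Vol}{\mathrm{Vol}}
\newcommand{\Var}{\mathrm{Var}}
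\DeclareMathOperator{\Spec}{Spec}

\begin{document}

\title[Products of Fano hypersurfaces]{Stable birational types of products of Fano hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that very general complex Fano hypersurfaces of degree at
least four satisfy no multiplicative relation up to stable birational
equivalence, even after multiplication by an arbitrary variety. Their
classes in the Grothendieck ring modulo the affine line are therefore
algebraically independent. The proof rests on degenerations of quartic
$n$-folds that carry unramified symbols of degree greater than $n/3$.
\end{abstract}

\maketitle

\section*{Introduction}

Let $\SB_\C$ be the monoid of stable birational classes of smooth
projective complex varieties under product, and write $\sim$ for stable
birational equivalence. By Larsen and Lunts \cite{LL}, the monoid ring
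$\Z[\SB_\C]$ is the quotient $K_0(\Var_\C)/(\LL)$ of the Grothendieck
ring of varieties by the class of the affine line. Cancellation fails
in $\SB_\C$, already for abelian varieties \cite{Poonen}. Relations can
often be excluded by means of holomorphic forms or the maximal
rationally connected quotient, as in \cite{LL} and \cite{LiuSebag}.
These invariants are trivial on Fano hypersurfaces.

\begin{problem}
Determine the multiplicative relations in $\SB_\C$ among very general
Fano hypersurfaces.
\end{problem}

The simplest possible relation is $X\sim\Spec\C$. It has been studied
by the specialization method of Voisin \cite{Voisin} and
Colliot-Th\'el\`ene--Pirutka \cite{CTP}. After work of Totaro
\cite{Totaro} and Schreieder \cite{Sch}, it was ruled out in all
dimensions by Hotchkiss \cite{Hotchkiss} in degree at least five, and
by B\"ohning, Graf von Bothmer, Pirutka, and Zhang \cite{BBPZ} in
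degree four. Liang and Xu \cite{LX} extended this to every
characteristic. A theorem of Shinder \cite{Shinder} then rules out
$X_1\sim X_2$ for a very general pair of the same degree and dimension.
These results do not exclude $X\times X\sim X$, or $X\times Y\sim Y$ for
a suitable variety $Y$.

We solve the problem in degree at least four.

\begin{theoremintro}
\label{thm:main}
Let $(X_1,\dots,X_q)$ be a very general tuple of complex hypersurfaces,
where $X_i$ has dimension $n_i$ and degree $d_i$ with
$4\le d_i\le n_i+1$. Let $a_i,b_i\ge0$ be integers. If
$$
X_1^{a_1}\times\dots\times X_q^{a_q}\times Y\times Y'\;\sim\;
X_1^{b_1}\times\dots\times X_q^{b_q}\times Y
$$
for some smooth projective complex varieties $Y$ and $Y'$, then
$a_i\le b_i$ for all $i$. If $Y'$ is a point, then $a_i=b_i$ for all
$i$.
\end{theoremintro}

We call a tuple \textsl{very general} if it has defining equations
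whose coefficients, taken all together, are algebraically independent
over $\Q$. The varieties $Y$ and $Y'$ may depend on the $X_i$ in any
way. It follows that the classes $[X_i]$ are algebraically independent
in $K_0(\Var_\C)/(\LL)$, see Corollary~\ref{cor:poly}.

We deduce Theorem~\ref{thm:main} from a lower bound that grows linearly
with the dimension of the product. It needs no Fano hypothesis.

\begin{theoremintro}
\label{thm:dim}
Let $(X_1,\dots,X_q)$ be a very general tuple of complex hypersurfaces
of dimensions $n_i\ge3$ and degrees $d_i\ge4$, and let
$W=X_1^{a_1}\times\dots\times X_q^{a_q}$. If $W\times W'\sim T$ for
smooth projective varieties $W'$ and $T$, then
$$
\dim T\;\ge\;\sum_i a_i\bigl(\lfloor n_i/3\rfloor+1\bigr)\;\ge\;\tfrac13\dim W .
$$
\end{theoremintro}

We do not claim that the constant $1/3$ is optimal. It can be replaced
by one that tends to $1$ as the degrees and dimensions grow
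(Remark~\ref{rem:large}). We prove nothing about cubics, nor about
tuples whose members are only individually very general.

In \S\ref{sec:level} we discuss the support of the generic zero-cycle
and its behavior under specialization. In \S\ref{sec:quadrics} we bound
this support from below for products of certain affine quadric bundles.
These are variants of Schreieder's examples \cite{Sch}, which descend
from those of Colliot-Th\'el\`ene and Ojanguren \cite{CTO}.

In \S\ref{sec:quartics} we degenerate hypersurfaces to these bundles
and prove Theorem~\ref{thm:dim}. The device of rescaling the normal
directions of a toric variety in a sum of products of binomial quadrics
is due to \cite{BBPZ}. They use Segre varieties and obtain symbols of
degree logarithmic in $n$. We use much sparser monomial embeddings and
obtain degree linear in $n$. For hypersurfaces of degree at least five,
symbols of degree about $n/2$ appear in \cite{Hotchkiss}.

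In \S\ref{sec:proof} we prove Theorem~\ref{thm:main}, using the volume
homomorphism of Nicaise and Shinder \cite{NS} to isolate one factor at
a time.

All fields have characteristic zero and all varieties are integral. We
write $H^m(F)$ for Galois cohomology with coefficients in $\Z/2$.

\section{The support of the generic zero-cycle}
\label{sec:level}

Let $k$ be algebraically closed and let $U$ be a smooth $k$-variety.
Its generic point defines a class $\delta_U\in\CH_0(U_{k(U)})$.

\begin{defin}
We say that $U$ has \textsl{level at least $e$} if $\delta_U$ is not in
the image of $\CH_0(V_{k(U)})$ for any closed subset $V\subset U$ of
dimension less than $e$.
\end{defin}

This forces $e\le\dim U$. By the localization sequence, it means that
$\delta_{U\smallsetminus V}\ne0$ for all such $V$. If a dense open
subset of $U$ has level at least $e$, then so does $U$. For proper
varieties, notions of this kind are studied in \cite{CL}. The use of
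nonproper families in the next lemma follows \cite{LS} and \cite{LZ}.

\begin{lemma}
\label{lem:spec}
Let $R=k[\tau]_{(\tau)}$ and let $\cU$ be a smooth separated $R$-scheme
of finite type with geometrically integral fibers. If the special fiber
has level at least $e$, then so does the geometric generic fiber.
\end{lemma}
\begin{proof}
Suppose that $\delta$ vanishes on the complement of a closed subset $V$
of the geometric generic fiber, with $\dim V<e$. Both $V$ and the
rational equivalence are defined over a finite extension of $k(\tau)$.
Replace $R$ by a discrete valuation ring of that extension dominating
it. The residue field is still $k$.

The closure of $V$ meets the special fiber in a subset $V_0$ of
dimension less than $e$. Let $\cU'$ be the complement of this closure,
and let $A$ be the local ring of $\cU'$ at the generic point of its
special fiber. Then $A$ is a discrete valuation ring, and
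$\cU'\times_R A\to\Spec A$ has a tautological section, whose two fibers
are the generic zero-cycles. The specialization homomorphism
\cite[\S20.3]{Fulton} takes one to the other. Hence $\delta$ vanishes on
the complement of $V_0$ in the special fiber, a contradiction.
\end{proof}

\begin{lemma}
\label{lem:factor}
Let $W$, $W'$, and $T$ be smooth projective $k$-varieties with
$W\times W'\sim T$. If $W$ has level at least $e$, then $\dim T\ge e$.
\end{lemma}
\begin{proof}
Choose a smooth projective variety $Z$ with birational morphisms to
$W\times W'\times\P^a$ and to $T\times\P^b$. Let $T'\to Z$ be a
resolution of the strict transform of $T\times\{y\}$, for a general
$y\in\P^b(k)$. Put $F=k(W)$. By the birational invariance of $\CH_0$
\cite[Ex.~16.1.11]{Fulton}, both $\CH_0(T'_F)$ and $\CH_0(Z_F)$ map
isomorphically to $\CH_0(T_F)$. Thus $\CH_0(T'_F)\to\CH_0(Z_F)$ is an
isomorphism. Since $W'$ has a $k$-point, $\CH_0(Z_F)\to\CH_0(W_F)$ is
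surjective. So $\delta_W$ is supported on the image of $T'$ in $W$,
which has dimension at most $\dim T$.
\end{proof}

\section{Products of affine quadric bundles}
\label{sec:quadrics}

In this section and the next, $k$ is an algebraic closure of the
rational function field $\C(s)$. A \textsl{monomial} is a Laurent
monomial in $x_1,\dots,x_m$ with coefficient $1$. Its \textsl{class} is
its exponent vector modulo $2$.

\begin{defin}
\label{def:datum}
A \textsl{datum} of size $(m,r)$, with $m,r\ge2$, consists of monomials
$c_0,\dots,c_r,P$ and a Laurent polynomial
$G\in\Q[x_1^{\pm1},\dots,x_m^{\pm1}]$ such that:
\begin{enumerate}
\item the classes of $c_0,\dots,c_r$ are pairwise distinct;
\item $P$ has the class of one of $c_1,\dots,c_r$;
\item $P/c_0=x^{2p}$, where $p\in\frac12\Z^m$ is an interior point, in
$\R^m$, of the Newton polytope of $G$.
\end{enumerate}
We put $g=s\,c_0G^2+P$ and attach to the datum the $k$-scheme
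$$
U=\{c_1\eta_1^2+\dots+c_r\eta_r^2+g=0\}\subset\Gm^m\times\A^r .
$$
\end{defin}

The scheme $U$ is integral, since $r\ge2$ and $g\ne0$. It is also
smooth. Indeed, a singular point would satisfy $\eta=0$ and lie over a
singular point of $\{g=0\}$. But $\{g=0\}$ is the fiber of
$c_0G^2/P\colon\Gm^m\to\A^1$ over the transcendental value $-1/s$, so
it is smooth by generic smoothness.

\begin{lemma}
\label{lem:boundary}
Let $\OO$ be a complete discrete valuation ring containing $k$, with
fraction field $K$. If a point $(x,\eta)\in U(K)$ does not lie in
$U(\OO)$, then the symbol $\alpha=(x_1,\dots,x_m)$ vanishes in $H^m(K)$.
\end{lemma}
\begin{proof}
By (1), the form $\langle c_0,\dots,c_r\rangle$ is a subform of the
Pfister form $\bigotimes_i\langle1,x_i\rangle$. As $-1$ is a square,
$\alpha$ vanishes whenever this subform is isotropic over $K$, by
\cite{EL}. Let $v$ be the valuation and put $w=(v(x_1),\dots,v(x_m))$.

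Assume first that $w=0$. Then $v(g)\ge0$, and $v(\eta_j)<0$ for some
$j$. By Hensel's lemma, $c_j\eta_j^2+g$ is $c_j$ times a nonzero square.
The equation of $U$ then shows that $\langle c_1,\dots,c_r\rangle$ is
isotropic.

Now assume that $w\ne0$. A monomial change of coordinates in
$\mathrm{GL}_m(\Z)$ preserves $\alpha$ and conditions (1)--(3). So we
may suppose that $v(x_1)>0$ and that $x_2,\dots,x_m$ are units. If their
residues are algebraically dependent over $k$, they generate a field of
cohomological dimension at most $m-2$. The symbol $(x_2,\dots,x_m)$
then vanishes over the residue field, hence over $K$, and $\alpha=0$.

If the residues are algebraically independent, every nonzero
coefficient of $G$, viewed as a Laurent polynomial in $x_1$, is a unit.
Then $v(G)$ is the minimum of $\langle w,-\rangle$ on the Newton
polytope. By (3) we get $v(G)<\langle w,p\rangle$, that is,
$v(c_0G^2)<v(P)$. Hence $g$ is $c_0$ times a nonzero square, and
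$\langle c_0,\dots,c_r\rangle$ is isotropic.
\end{proof}

\begin{prop}
\label{prop:product}
Let $U_1,\dots,U_N$ be attached to data of sizes $(m_i,r_i)$,
repetitions being allowed. Then $U=U_1\times\dots\times U_N$ has level
at least $M=m_1+\dots+m_N$.
\end{prop}
\begin{proof}
Let $\beta\in H^M(k(U))$ be the symbol formed by all $M$ torus
coordinates. We first show that $\beta\ne0$. Otherwise $\beta$ vanishes
over $E(U)$ for some finite extension $E/\C(s)$. Choose a place of $E$
above $s=0$. The equations define a model of $U$ over its valuation
ring, with special fiber the product of the varieties
$\{\sum c_j\eta_j^2+P=0\}$. Over the function field of its torus, each
of these is a smooth affine quadric, and it has a rational point by
(2). We thus obtain a discrete valuation of $E(U)$ whose residue field
is purely transcendental over the rational function field of the $M$
torus coordinates. The entries of $\beta$ are units for this valuation,
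and the symbol of their residues is nonzero. This is a contradiction.

Let $\overline U$ be a smooth projective compactification of $U$ whose
boundary $D$ is a divisor with smooth components. The valuation of a
component $D_0$ has no center on $U$, hence no center on some $U_i$. By
Lemma~\ref{lem:boundary}, $\beta$ vanishes over the completion of $k(U)$
at $D_0$. So $\beta$ is unramified on $\overline U$, with value zero at
the generic point of $D_0$. An unramified class has a value at every
point of a smooth variety, compatibly with restriction to smooth
subvarieties \cite[\S4.1]{CT}. It follows that $\beta$ has value zero at
every point of $D$. If $V\subset\overline U$ is closed of dimension
less than $M$, then $\beta$ also has value zero at every point of $V$,
for reasons of cohomological dimension.

Put $F=k(U)$. Evaluation of $\beta$ followed by corestriction defines a
homomorphism $\CH_0(\overline U_F)\to H^M(F)$, see \cite[\S2]{Mer}. It
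kills the cycles supported on $(V\cup D)_F$ and sends
$\delta_{\overline U}$ to $\beta\ne0$. By localization, $\delta_U$ is
not supported on $V\cap U$.
\end{proof}

\section{Degenerations of hypersurfaces}
\label{sec:quartics}

\subsection{Quartic data}
Given monomials $u_1,\dots,u_h$, put
$$
\cA_j=\{1,x_1,\dots,x_m,u_1,\dots,u_j\}\qquad(0\le j\le h).
$$
Write $\cA_j^{\,e}$ for the set of products of $e$ elements of $\cA_j$.

\begin{defin}
\label{def:quartic}
A datum of size $(m,r)$ is \textsl{quartic} if there are monomials
$u_1,\dots,u_h$, with $0\le h\le r$, such that:
\begin{enumerate}
\item[(a)] for $1\le j\le h$ we have $c_j=a_ja_j'$, with
$a_j,a_j'\in\cA_{j-1}$ and $a_ju_j,\,a_j'u_j\in\cA_{j-1}^{\,2}$;
\item[(b)] for $h<j\le r$ we have $c_j\in\cA_h^{\,2}$;
\item[(c)] $P$ and all monomials of $c_0G^2$ lie in $\cA_h^{\,4}$.
\end{enumerate}
\end{defin}

\begin{lemma}
\label{lem:data}
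For every $n\ge3$ there is a quartic datum of size $(m,r)$ with
$m+r=n+1$ and $m\ge\lfloor n/3\rfloor+1$.
\end{lemma}
\begin{proof}
We take for $u_1,\dots,u_h$ an initial segment of the sequence
$$
x_1x_2,\quad x_2^{-1},\quad x_2x_3,\quad x_3^{-1},\quad\dots,\quad
x_{m-1}x_m,\quad x_m^{-1}.
$$
For $j\le h$ we put $c_j=a_ja_j'$ according to the following table,
which verifies (a).
$$
\renewcommand{\arraystretch}{1.25}
\begin{array}{l|cc|cc|c}
u_j & a_j & a_j' & a_ju_j & a_j'u_j & \text{class of }c_j\\ \hline
x_1x_2 & 1 & 1 & x_1\cdot x_2 & x_1\cdot x_2 & 1\\
x_i^{-1}\ (i\ge2) & x_i & x_{i-1}x_i & 1 & x_{i-1} & x_{i-1}\\
x_{i-1}x_i\ (i\ge3) & x_{i-2} & x_{i-1}^{-1} &
(x_{i-2}x_{i-1})\cdot x_i & x_i & x_{i-2}x_{i-1}
\end{array}
$$

\textsl{The case $n\ge9$.} Let $m=\lfloor n/3\rfloor+1\ge4$ and
$h=2m-2$. Then $r-h\in\{0,1,2\}$. Take the remaining $c_j$ among $x_m$
and $x_{m-1}x_m$, and put
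$$
c_0=x_1x_3,\qquad G=1+x_1+\sum_{i=2}^m(x_i+x_i^{-1}),\qquad P=x_1^2x_3 .
$$
The classes of $c_1,\dots,c_h$ are those of $1$, of
$x_1,\dots,x_{m-1}$, and of $x_1x_2,\dots,x_{m-2}x_{m-1}$. This gives
(1). It also gives (2), because $3\le m-1$. The Newton polytope of $G$
is $\{y_1\ge0,\ y_1+\sum_{i\ge2}|y_i|\le1\}$, and
$p=(\frac12,0,\dots,0)$ is interior to it. The monomials of $G$ lie in
$\cA_h$, whence (c).

\textsl{The case $5\le n\le8$.} Let $m=h=3$, so that $c_1,c_2,c_3$ have
the classes of $1,x_1,x_1x_2$. Take the remaining $n-5$ monomials $c_j$
among $x_3$, $x_1x_3$, and $x_2x_3$, and put
$$
c_0=x_2,\qquad G=x_2^{-2}+x_2+x_1^2x_2+x_3^2,\qquad P=x_1x_2x_3^2 .
$$
Conditions (1) and (2) are clear. The Newton polytope is a tetrahedron,
and
$$
p=(\tfrac12,0,1)=\tfrac16(0,-2,0)+\tfrac1{12}(0,1,0)
+\tfrac14(2,1,0)+\tfrac12(0,0,2)
$$
is interior to it. Condition (c) follows from
$$
G=u_2^2+x_2+x_1u_1+x_3^2,\qquad c_0G=u_2+x_2^2+u_1^2+x_3u_3 .
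$$

\textsl{The case $n=3,4$.} Let $m=2$ and $h=0$. Take $c_0=1$,
$c_1=x_1$, $c_2=x_2$, and also $c_3=x_1x_2$ if $n=4$. Put
$G=1+x_1^2+x_2^2$ and $P=x_1x_2^2$, so that $p=(\frac12,1)$. All the
conditions are immediate.
\end{proof}

\subsection{The degeneration}

\begin{prop}
\label{prop:degen}
Let $U$ be attached to a quartic datum of size $(m,r)$. There is a
polynomial $\Phi\in\Q(s,\tau)[x_1,\dots,x_m,z_1,\dots,z_r]$ of degree at
most $4$ with the following property. For every $H\in\C[x,z]$, the
scheme $\{\Phi+\tau H=0\}\subset\Gm^m\times\A^r$ over $k(\tau)$ is the
generic fiber of a flat affine $k[\tau]_{(\tau)}$-scheme of finite type
with special fiber $U$.
\end{prop}
\begin{proof}
Represent the monomial $u_j$ by the variable $z_j$. In this way an
element $b\in\cA_j^{\,e}$, with a chosen factorization, lifts to a
monomial $\widetilde b$ of degree at most $e$ in $x,z_1,\dots,z_j$, with
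nonnegative exponents. By (c), $g$ lifts to a polynomial $\widetilde g$
of degree at most $4$. For $j\le h$, condition (a) provides polynomials
of degree at most $2$,
$$
f_j=\widetilde{a_j}\,z_j-\widetilde{a_ju_j},\qquad
f_j'=\widetilde{a_j'}\,z_j-\widetilde{a_j'u_j},
$$
in which the lifts involve only $x,z_1,\dots,z_{j-1}$. Set $e_j=h+1-j$
and, using (b),
$$
\Phi=\sum_{j=1}^h\tau^{-2e_j}f_jf_j'
+\sum_{j=h+1}^r\widetilde{c_j}\,z_j^2+\widetilde g .
$$
Now change coordinates on $\Gm^m\times\A^r$ over $k(\tau)$ by
$$
z_j=u_j(x)+\tau^{e_j}\eta_j\quad(j\le h),\qquad z_j=\eta_j\quad(j>h).
$$
We compute in $k[\tau][x^{\pm1},\eta]$. For $i<j\le h$ we have
$z_i\equiv u_i$ modulo $\tau^{e_j+1}$. Hence
$$
f_j\equiv\tau^{e_j}a_j\eta_j,\qquad f_j'\equiv\tau^{e_j}a_j'\eta_j
\pmod{\tau^{e_j+1}}.
$$
Moreover $\widetilde{c_j}\equiv c_j$ and $\widetilde g\equiv g$ modulo
$\tau$. So $\Phi+\tau H$ lies in $k[\tau][x^{\pm1},\eta]$ and reduces
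modulo $\tau$ to $\sum c_j\eta_j^2+g$. As this is nonzero, the
hypersurface defined by $\Phi+\tau H$ is flat over $k[\tau]_{(\tau)}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dim}]
For each $i$, choose a datum for $n_i$ by Lemma~\ref{lem:data}. Let
$U_i$ be its variety and $\Phi_i$ its polynomial. Choose complex
polynomials $H_i$ of degree $d_i$ whose coefficients are jointly
algebraically independent over $\Q$, hence over $\Q(s,\tau)$. The
coefficients of the polynomials $\Phi_i+\tau H_i$ are then jointly
algebraically independent over $\Q$. So there is an isomorphism of
fields $\overline{k(\tau)}\cong\C$ that carries the projective
hypersurfaces they define to $X_1,\dots,X_q$.

The models $\cU_i$ of Proposition~\ref{prop:degen} are flat, with smooth
and geometrically integral fibers. The same holds for the fiber product
$\prod\cU_i^{a_i}$. Its special fiber $\prod U_i^{a_i}$ has level at
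least $M=\sum a_i(\lfloor n_i/3\rfloor+1)$, by
Proposition~\ref{prop:product}. Its geometric generic fiber is a dense
open subset of $W$. By Lemma~\ref{lem:spec}, $W$ has level at least
$M$, and Lemma~\ref{lem:factor} gives $\dim T\ge M$.
\end{proof}

\begin{remark}
\label{rem:large}
Suppose that a factor has dimension $n\ge3$ and degree $d\ge2e+1$, with
$e\ge3$. Then $\lfloor n/3\rfloor+1$ may be replaced by $m=n+1-r$, where
$r=\max(2,\lceil(n+1)/e\rceil)$. To see this, divide $x_1,\dots,x_m$
into $r$ nonempty blocks of size at most $e-1$, with products
$\pi_1,\dots,\pi_r$. Take
$$
\Phi=\tau^{-2}\sum_{j=1}^r x_j(\pi_jz_j-1)^2
+s\Bigl(\sum_i x_i+\sum_j z_j\Bigr)^2+x_1 ,
$$
which has degree at most $d$. The substitution
$z_j=\pi_j^{-1}+\tau\eta_j$ leads to the datum $c_0=1$,
$c_j=x_j\pi_j^2$, $P=x_1$, $G=\sum x_i+\sum\pi_j^{-1}$. Condition (3)
holds because the origin is interior to the Newton polytope and $p$ is
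the midpoint between it and a vertex. The rest of the proof is
unchanged.
\end{remark}

\section{Proof of the main result}
\label{sec:proof}

\subsection{Growth of powers}
For a smooth projective complex variety $W$, define
$$
\lambda(W)=\min\{\dim T\;:\;W\times W'\sim T\text{ for some }W'\},
$$
where $W'$ and $T$ are smooth and projective. This is a stable
birational invariant. It satisfies $\lambda(W)\le\dim W$ and
\begin{equation}
\label{eq:sub}
\lambda(W_1)\le\lambda(W_1\times W_2)\le\lambda(W_1)+\lambda(W_2).
\end{equation}
By subadditivity, the limit $\mu(W)=\lim_{c\to\infty}\lambda(W^c)/c$
exists. Theorem~\ref{thm:dim} shows that
\begin{equation}
\label{eq:mu}
n/3\le\mu(X)\le n
\end{equation}
for a very general hypersurface $X$ of dimension $n\ge3$ and degree at
least $4$.

\subsection{The volume homomorphism}
Let $K=\bigcup_j\C(\!(t^{1/j})\!)$. We use the following theorem, which
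is due to \cite{NS} for semistable models and is stated in this form in
\cite{NO}.

\begin{theorem}[Nicaise--Shinder, Nicaise--Ottem]
\label{thm:vol}
There is a ring homomorphism $\Vol\colon\Z[\SB_K]\to\Z[\SB_\C]$ with the
following property. If a smooth projective $K$-variety $Z$ has a proper
strictly toroidal model, for instance a strictly semistable one, then
$$
\Vol[Z]=\sum_E(-1)^{\dim Z-\dim E}[E],
$$
where $E$ runs over the strata of the special fiber.
\end{theorem}

In particular, $\Vol[Z_K]=[Z]$ for a complex variety $Z$. The
degeneration in the first part of the next lemma is the one used in
\cite{Shinder}.

\begin{lemma}
\label{lem:vol}
Let $Z$ be a smooth projective $K$-variety.
\begin{enumerate}
\item[(i)] If $Z=\{y_1\cdots y_d+tH=0\}\subset\P^{n+1}_K$, where the
$y_i$ are distinct coordinates, $d\le n+1$, and $H$ is a general complex
form of degree $d$, then $\Vol[Z]=1$.
\item[(ii)] If $Z$ is rationally connected, then $\Vol[Z]$ is a
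combination of classes of varieties of dimension at most $\dim Z$, and
$[B]\cdot\Vol[Z]\ne0$ for every smooth projective rationally connected
complex variety $B$.
\end{enumerate}
\end{lemma}
\begin{proof}
In (i), the hypersurface $H=0$ is transverse to all coordinate
subspaces, so the given equation defines a strictly toroidal model. Its
strata are linear spaces, indexed by the nonempty subsets of
$\{1,\dots,d\}$. Hence $\Vol[Z]=\sum_{j=1}^d(-1)^{j-1}\binom dj=1$.

In (ii), choose a strictly semistable model. This gives the first
assertion. The holomorphic Euler characteristic defines a ring
homomorphism $\chi\colon\Z[\SB_\C]\to\Z$. By flatness and the
Mayer--Vietoris resolution of the structure sheaf of the special fiber,
we have $\chi(\Vol[Z])=\chi(Z,\OO_Z)=1$. Therefore
$\chi([B]\cdot\Vol[Z])=1$.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
It suffices to show that $a_1\le b_1$, since the last assertion follows
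by symmetry. Put $A=\prod X_i^{a_i}$ and $B=\prod X_i^{b_i}$. These are
Fano varieties, hence rationally connected. Fix $c\ge1$. Applying the
given relation $c$ times, we get
\begin{equation}
\label{eq:iterate}
A^c\times Y\times(Y')^c\;\sim\;B^c\times Y .
\end{equation}

The volume of $Y$ could be zero, so we first replace $Y$ by a rationally
connected variety. Maximal rationally connected fibrations are
compatible with birational maps \cite[IV.5]{Kollar}. Their bases are not
uniruled \cite{GHS}, so multiplying by a rationally connected variety
changes only the fibers. Thus \eqref{eq:iterate} identifies the bases
for $Y\times(Y')^c$ and for $Y$ birationally. Let $\Omega$ be an
algebraic closure of the function field of this common base. Passing to
geometric generic fibers gives
\begin{equation}
\label{eq:omega}
A_\Omega^c\times Z'\;\sim\;B_\Omega^c\times Z
\end{equation}
over $\Omega$. Here $Z$ and $Z'$ are smooth, projective, and rationally
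connected, and $\dim Z\le\dim Y$.

Choose complex forms $H_2,\dots,H_q$ of degrees $d_2,\dots,d_q$ whose
coefficients, together with those of $X_1$, are algebraically
independent over $\Q$. The fields $\Omega$ and $K$ are algebraically
closed and have the cardinality of the continuum. So there is an
isomorphism $\Omega\cong K$ that fixes the coefficients of $X_1$ and
takes the equation of $X_i$ to $y_1\cdots y_{d_i}+tH_i$ for $i\ge2$.
Transport \eqref{eq:omega} to $K$ and apply $\Vol$. By
Lemma~\ref{lem:vol}(i),
$$
[X_1^{a_1c}]\cdot\Vol[Z']=[X_1^{b_1c}]\cdot\Vol[Z]
\qquad\text{in }\Z[\SB_\C].
$$
By Lemma~\ref{lem:vol}(ii) the right side is nonzero, so some element of
$\SB_\C$ occurs on both sides. That is,
$X_1^{a_1c}\times E'\sim X_1^{b_1c}\times E$ for some $E$ and $E'$ with
$\dim E\le\dim Y$. Now \eqref{eq:sub} yields
$$
\lambda(X_1^{a_1c})\le\lambda(X_1^{b_1c})+\dim Y .
$$
Divide by $c$ and let $c$ tend to infinity. We obtain
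$a_1\mu(X_1)\le b_1\mu(X_1)$, and $\mu(X_1)>0$ by \eqref{eq:mu}.
\end{proof}

\begin{cor}
\label{cor:poly}
Let $X_1,\dots,X_q$ be as in Theorem~\ref{thm:main}.
\begin{enumerate}
\item[(i)] Their classes generate a free abelian group of rank $q$ in
the group completion of $\SB_\C$.
\item[(ii)] Let $k_0\subset\C$ be a countable algebraically closed field
over which their coefficients are algebraically independent. Then the
homomorphism
$$
\bigl(K_0(\Var_{k_0})/(\LL)\bigr)[T_1,\dots,T_q]\longrightarrow
K_0(\Var_\C)/(\LL),\qquad T_i\longmapsto[X_i],
$$
is injective.
\end{enumerate}
\end{cor}
\begin{proof}
Part (i) restates the last assertion of Theorem~\ref{thm:main}. For
(ii), by \cite{LL} it suffices to show that the map of monoids
$\SB_{k_0}\times\Z_{\ge0}^q\to\SB_\C$ is injective. Suppose that
$$
(Y_1)_\C\times\prod X_i^{a_i}\;\sim\;(Y_2)_\C\times\prod X_i^{b_i},
$$
with $Y_1$ and $Y_2$ smooth and projective over $k_0$. As above, choose
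a $k_0$-isomorphism $\C\cong K$ that takes every $X_i$ to a hypersurface
as in Lemma~\ref{lem:vol}(i). Applying $\Vol$ gives
$(Y_1)_\C\sim(Y_2)_\C$. Since $k_0$ is algebraically closed, this implies
$Y_1\sim Y_2$. Theorem~\ref{thm:main} then gives $a_i=b_i$ for all $i$.
\end{proof}

\end{document}
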